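\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,dsfont,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand\1{{\mathds 1}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\bE{{\mathbb E}}
\def\bu{{\mathbf u}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cS{{\mathcal S}}
\def\cW{{\mathcal W}}
\def\fM{{\mathfrak M}}
\def\fD{{\mathfrak D}}
\def\sy{{\mathsf y}}
\def\rd{{\mathrm d}}
\def\HS{{\rm HS}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Re}{\operatorname{Re}}

\title[Ferromagnetism of the unrestricted HF electron gas]{Ferromagnetism of the unrestricted Hartree-Fock electron gas in two dimensions}
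\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the two-dimensional electron gas with interaction $1/|x|$ in Hartree-Fock theory, with no symmetry imposed on the states. We prove that every ground state is fully spin polarised when the density is below a threshold which does not depend on the (large) number of electrons. We also prove that it is then an insulating Wigner solid: each electron is exponentially localised at its own site and the mean-field operator has a gap. The sites are not assumed to form a lattice.
\end{abstract}

\bigskip

In 1929, Bloch~\cite{Bloch} argued that a dilute electron gas should be ferromagnetic, because in Hartree-Fock (HF) theory the polarised Fermi sea has a lower energy than the unpolarised one. Gontier and Lewin~\cite{GL} made this a theorem by determining all the minimisers among \emph{translation-invariant} states, for Coulomb and Riesz interactions in any dimension. However, as Wigner~\cite{Wigner} predicted, electrons localise at low density. The polarised Fermi sea is then far from being a ground state, and Bloch's comparison does not tell what the spins really do; see the conclusion of~\cite{GHL}.

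In this article we answer the question for the two-dimensional electron gas, without any restriction on the HF state. At low density, \emph{all the minimisers are fully polarised}. This is an exact statement, uniform in the size of the system: not one spin is reversed or tilted. Computations over periodic states predict such a phase for $r_s\gtrsim2.6$, after several unpolarised crystalline phases at higher density~\cite{TTN,BDHB}.

The previous rigorous results that we know for the unrestricted HF gas concern high densities~\cite{BDDH,GHL}. On a lattice, Bach, Lieb and Solovej~\cite{BLS} proved that the HF ground state of the Hubbard model is fully polarised at infinite repulsion, and antiferromagnetic at half filling. Bach, Lieb and Travaglia~\cite{BLT} obtained full polarisation at large finite repulsion and low filling, among states with collinear spins. For classical point charges in the plane, proofs of the optimality of the triangular lattice have recently been announced~\cite{OpenAI,MS}. We do not use them. The spin couplings are of order $e^{-c\sqrt{r_s}}$ and a single defect could carry a reversed spin, so we need information at every site of an actual quantum minimiser.

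The mechanism is not Bloch's. Consider two localised orbitals $\phi_j,\phi_k$ and their overlap charge $\omega=\overline{\phi_k}\phi_j$. Aligning the two spins gains the Coulomb self-energy of $\omega$, and costs an amount proportional to $\int\omega$ because of the Pauli principle. The two effects have the same exponential order. We show that $\omega$ can only carry a net charge near the curve where the two electrons see the same potential. A charged curve has infinite self-energy, hence the gain always wins. A similar effect makes the Heitler-London coupling of two distant hydrogen atoms ferromagnetic, contrary to the exact one~\cite{Herring}. Our theorem is about HF theory; the magnetism of the correlated Wigner crystal is attributed to ring exchange~\cite{BCC}. Our proof does not cover three dimensions, it gives no numerical value for the threshold, and it does not show that the sites are periodic.

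\section{Unrestricted Hartree-Fock model}

\subsection{Hartree-Fock energy}

We place $N$ electrons on the torus $\T=\R^2/L\Z^2$ with $L^2=N$, and write $|x|$ for the distance to the origin. The periodic Coulomb potential in a neutralising background is
$$w(x)=\frac{c_w}{L}+\frac{2\pi}{L^2}\sum_{p\in(2\pi/L)\Z^2\setminus\{0\}}\frac{e^{ip\cdot x}}{|p|}.$$
The constant $c_w$ only shifts the energy, and we choose it so that $\min w=1/L$. By scaling, $c/|x|\leq w(x)\leq C/|x|$ and $|\partial^\alpha w|\leq C^{1+|\alpha|}\alpha!\,|x|^{-1-|\alpha|}$, whereas $w-1/|x|$ tends to zero locally with all its derivatives as $L\to\infty$. We set
$$D(f,g)=\iint \overline{f(x)}\,w(x-y)\,g(y)\,\rd x\,\rd y,\qquad D(f)=D(f,f).$$

The spin space is a separable Hilbert space $\cS$, with scalar product written $n^*n'$. Electrons correspond to $\cS=\C^2$. A HF state is an orthogonal projection $\gamma$ of rank $N$ on $L^2(\T,\cS)$, with range in $H^1$. We denote by $\rho(x)={\rm tr}_\cS\,\gamma(x,x)$ its density and by $|\gamma(x,y)|$ the Hilbert-Schmidt norm of its kernel. Its energy is
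$$\cE(\gamma)=h^2\Tr(-\Delta\gamma)+\frac12\iint w(x-y)\Big(\rho(x)\rho(y)-|\gamma(x,y)|^2\Big)\rd x\,\rd y.$$
The density has been scaled to one. In terms of the Wigner-Seitz radius we have $h^2=(2\sqrt\pi\,r_s)^{-1}$, so low density means small $h$. We study
\begin{equation}\label{eq:E}
\boxed{E_\cS(h,N):=\inf\big\{\cE(\gamma),\ \gamma=\gamma^*=\gamma^2,\ \Tr\gamma=N\big\}.}
\end{equation}

\subsection{Polarised states and the no-spin energy}

A state is \emph{fully polarised} if $\gamma=\gamma_0\otimes nn^*$ for a projection $\gamma_0$ on $L^2(\T,\C)$ and a unit vector $n\in\cS$. The lowest energy of such states is the no-spin energy $E_\C(h,N)$. In general the spin of each orbital may depend on the position, and
\begin{equation}\label{eq:order}
E_{\ell^2}(h,N)\leq E_\cS(h,N)\leq E_\C(h,N).
\end{equation}

\section{Main results on HF ground states}

\subsection{Existence of minimisers}

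The following lemma is proved in Appendix~\ref{app:existence}.

\begin{lemma}[Existence of minimisers]\label{lem:existence}
The infimum~\eqref{eq:E} is attained. A minimiser $\gamma$ commutes with its mean-field operator
$$F=-h^2\Delta+\Phi-K,\qquad \Phi=w*\rho,\qquad K(x,y)=w(x-y)\gamma(x,y).$$
\end{lemma}

We call $\mu$ the largest eigenvalue of $F$ on $\Ran\gamma$.

\subsection{Ferromagnetism at low density}

\begin{theorem}[Saturated ferromagnetism]\label{thm:ferro}
There are $h_0>0$ and $N_0$ such that, for all $h\leq h_0$, all $N\geq N_0$ and any spin space $\cS$, every minimiser of~\eqref{eq:E} has the form
$$\boxed{\gamma=\gamma_0\otimes nn^*}$$
where $\gamma_0$ minimises the no-spin problem and $n\in\cS$ is a constant unit vector. In particular, $E_{\C^2}(h,N)=E_\C(h,N)$.
\end{theorem}

\begin{remark}[Magnetic transition]
The conclusion fails at high density. The kinetic energy of a polarised state is at least $(2\pi-o(1))h^2N$ for large $N$, and its interaction energy is at least $c_wN^2/(2L)-CN$ (replace $w$ by the function $w_1$ of Section~\ref{sec:apriori}). An unpolarised Fermi sea has energy at most $(\pi+o(1))h^2N+c_wN^2/(2L)$. Hence $E_{\C^2}<E_\C$ for large $h$ and $N$.
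\end{remark}

\subsection{Wigner localisation}

The first part of the proof describes the charge of a minimiser.

\begin{theorem}[Wigner solid]\label{thm:solid}
There are $h_0,N_0,c,C>0$ such that the following holds for $h\leq h_0$, $N\geq N_0$ and any minimiser $\gamma$ of~\eqref{eq:E}. There exist sites $x_1,\dots,x_N\in\T$, at mutual distances at least $1/11$ and meeting every disc of radius $C$, such that, with $B_j=B(x_j,1/25)$,
\begin{itemize}
\item each disc contains one electron: $|\int_{B_j}\rho-1|\leq e^{-c/h}$;
\item unless $x$ and $y$ belong to the same disc $B_j$,
\begin{equation}\label{eq:decay}
|\gamma(x,y)|\leq e^{-c(1+|x-y|)/h};
\end{equation}
\item there is a gap: $F\geq\mu+c$ on $(\Ran\gamma)^\perp$.
\end{itemize}
\end{theorem}

It suffices to prove both theorems for $\cS=\ell^2$. Indeed, Theorem~\ref{thm:ferro} for $\ell^2$ gives equality in~\eqref{eq:order}, so a minimiser for any $\cS$ is also a minimiser for $\ell^2$. The advantage of $\ell^2\simeq\ell^2\oplus\C$ is that a trial state can always use a \emph{new spin direction}. An orbital with such a spin is orthogonal to all the others and has no exchange with them.

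From now on $\cS=\ell^2$, $\gamma$ is a minimiser and $E=\cE(\gamma)$. The constants $c,C>0$ do not depend on $h$, $L$ or $\gamma$. By $o(1)$ we mean a quantity which tends to zero as $h\to0$ and $L\to\infty$, uniformly in $\gamma$ and in the position on $\T$, when the auxiliary parameters $a,R,\eps,\delta$ are fixed. All the statements are for $h$ small and $L$ large enough.

\section{Localisation: proof of Theorem~\ref{thm:solid}}

\subsection{A priori bounds}\label{sec:apriori}

Let $P_t$ be the periodisation of the Poisson kernel $(2\pi)^{-1}t(t^2+|x|^2)^{-3/2}$, that is, the kernel of $e^{-t\sqrt{-\Delta}}$. For $0<a\leq1$ we set
$$s_a=2\pi\int_0^aP_t\,\rd t,\qquad w_a=w-s_a=w*P_a-\frac{2\pi a}{L^2},\qquad \Phi_a=w_a*\rho.$$
Then $|x|^{-1}-(a^2+|x|^2)^{-1/2}\leq s_a\leq C\min(|x|^{-1},a^2|x|^{-3})$. The function $w_a$ and its Fourier coefficients are non-negative, and $|\nabla^2w_a|\leq C(a+|x|)^{-3}$.

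For an operator $A$ and a function $k=\sum_p k_pe^{ip\cdot x}$, let $A\circ k$ have the kernel $k(x-y)A(x,y)$. We have $\|A\circ k\|\leq\|A\|\sum|k_p|$. Let $\vartheta_R$ be a smooth cut-off to $|x|\lesssim R$, with $\vartheta_R\equiv1$ if $R\geq L/4$. A dyadic decomposition of $w$ gives
\begin{equation}\label{eq:far}
\big\|A\circ\big(w(1-\vartheta_R)\big)\big\|\leq C\|A\|/R.
\end{equation}

We write $(u\wedge v)(x,y)=u(x)\otimes v(y)-v(x)\otimes u(y)$ and
$$I(u,v)=\frac12\iint w(x-y)|u\wedge v|^2=D(|u|^2,|v|^2)-D(u^*v)\geq0.$$
Removing a unit vector $u$ from the range of a projection lowers the energy by $\langle u,Fu\rangle$. Replacing it by a unit vector $v$ orthogonal to the range changes the energy by $\langle v,Fv\rangle-\langle u,Fu\rangle-I(u,v)$. Giving $v$ a new spin direction, we find
\begin{equation}\label{eq:Mu}
-h^2\Delta+M_u\geq0,\qquad M_u:=w*(\rho-|u|^2)-\langle u,Fu\rangle.
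\end{equation}
We often use the orbital $\sqrt{P_a(\cdot-z)}$ with a new spin direction, which we call a \emph{bump at $z$}. Since $|\nabla P_a|\leq CP_a/a$, adding it to a projection $\gamma'$ of rank $N-1$ gives
\begin{equation}\label{eq:add}
E\leq\cE(\gamma')+w_a*\rho_{\gamma'}(z)+2\pi a+Ch^2a^{-2}.
\end{equation}
Splitting $w=w_a+s_a$, we also have, for any projection and any unit vector $u$ in its range,
\begin{equation}\label{eq:Flower}
\langle v,Fv\rangle\geq h^2\|\nabla v\|^2+\big\langle v,(\Phi_a-w_a(0))v\big\rangle+\frac12\iint s_a(x-y)|u\wedge v|^2.
\end{equation}

Let $\bu(x):\Ran\gamma\to\cS$ be the evaluation map $u\mapsto u(x)$. Then $\gamma(x,y)=\bu(x)\bu(y)^*$, $\rho=|\bu|^2$, and the HF equation reads
\begin{equation}\label{eq:system}
h^2\Delta\bu=\bu M,\qquad M(x):=\Phi(x)-F|_{\Ran\gamma}-w*(\bu^*\bu)(x).
\end{equation}
The hermitian matrix $M(x)$ satisfies $\langle u,M(x)u\rangle=M_u(x)$ for unit vectors $u$.

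\begin{lemma}[A priori bounds]\label{lem:apriori}
We have $\|\Phi_a-\mu\|_{C^1}\leq C_a$ and
$$\int_{B(z,1)}\rho+h^2|\nabla\bu|^2\leq C,\qquad \int_{B(z,R)}\rho\geq cR^2\quad\text{for }C\leq R\leq L/2.$$
In addition, $F-\mu+C\geq-h^2\Delta$ and $\Phi-\mu+C\geq w*|u|^2$ for every unit $u\in\Ran\gamma$. Finally, $|\Phi-\mu|+\|M\|\leq C/h$ and $|\bu|+|\nabla\bu|\leq h^{-C}$.
\end{lemma}

\begin{proof}
Removing an eigenfunction of eigenvalue $\mu$ and using~\eqref{eq:add} gives $\Phi_a\geq\mu-C$ for $a\in\{1/2,1\}$. With~\eqref{eq:Flower} and $\rho\geq|u|^2$, this proves the two inequalities on $F$ and $\Phi$.

Let $g=P_1(\cdot-z)$, which satisfies $|\Delta g|\leq Cg$, and let $\rho_2=\rho(x)\rho(y)-|\gamma(x,y)|^2\geq0$. We have $\int w_1(x-y)\rho_2\,\rd y\geq\rho(x)(\Phi_1(x)-w_1(0))$. Thus $\Tr g(F-\mu)\gamma\leq0$ implies
\begin{equation}\label{eq:local}
h^2\int g|\nabla\bu|^2+\iint g(x)s_1(x-y)\rho_2+\int g\rho\,(\Phi_1-\mu+C)\leq C'\int g\rho,
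\end{equation}
where the three terms on the left are non-negative. Choose $z$ to maximise $\nu=\int_{B(z,1)}\rho$. The second term is at least $c(\nu^2-\nu)$ and the right side is at most $C\nu$. Hence $\nu\leq C$, and the bound on $\nabla\bu$ follows.

Next, choose $z$ to maximise $\Phi_1$. Then $2\pi(\int g\rho-1)=\sqrt{-\Delta}\,\Phi_1(z)\geq0$. So a disc $B(z,C)$ has a mass at least $c$, and by~\eqref{eq:local} it contains a point where $\Phi_1\leq\mu+C$. The function $\Phi_1-\mu+C$ is the convolution of $P_{1/2}$ with a non-negative function, so its logarithm is uniformly Lipschitz. Therefore $\Phi_1(z)\leq\mu+C$. The bound on $\Phi_a$ follows from $\Phi_a=\Phi_1+(s_1-s_a)*\rho=P_{a/2}*\Phi_{a/2}-\pi a$.

We have $2\pi(P_R*\rho-1)=\sqrt{-\Delta}\,P_{R-1}*(\Phi_1-\mu)=O(1/R)$. The points at distance larger than $AR$ contribute $O(1/A)$ to $P_R*\rho$, which gives the lower bound on the mass. Finally, the inequality
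\begin{equation}\label{eq:Kato}
\int_{\R^2}\frac{|f(y)|^2}{|x-y|}\,\rd y\leq2\|f\|\,\|\nabla f\|
\end{equation}
gives $s_1*\rho\leq C/h$, and the bounds on $\bu$ are elliptic estimates for~\eqref{eq:system}.
\end{proof}

\subsection{The positions do not fluctuate}

Let $\Psi$ be the Slater determinant associated with $\gamma$, and let $X$ be the random configuration of positions and spins with law $|\Psi|^2$. This is a determinantal process on $\T\times{\mathbb N}$ (see~\cite{ST}). For a bounded real function $f$ of the position,
\begin{equation}\label{eq:det}
\begin{gathered}
\Var\sum_{x\in X}f(x)=\frac12\iint|f(x)-f(x')|^2|\gamma(x,x')|^2\leq\int f^2\rho,\\
\bE\,e^{\sum_{x\in X} f(x)}\leq e^{\int(e^f-1)\rho}.
\end{gathered}
\end{equation}
Let $\rho(\sy)$ be the intensity at $\sy=(y,\alpha)\in\T\times{\mathbb N}$. Given a particle at $\sy$, the others are described by the projection $\gamma^\sy=\gamma-|k_\sy\rangle\langle k_\sy|$, where $k_\sy=\gamma(\cdot,\sy)/\sqrt{\rho(\sy)}$. Note that $\int\rho(\sy)|k_\sy(x)|^2\rd\sy=\rho(x)$.

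\begin{lemma}\label{lem:fluct}
For fixed $R$, with probability $1-o(1)$ the particles in $B(z,R)$ are at mutual distances at least $1/9$. For fixed $\eps>0$,
\begin{equation}\label{eq:offdiag}
\iint_{|x-z|\leq1,\ |x-x'|\geq\eps}|\gamma(x,x')|^2=o(1).
\end{equation}
\end{lemma}

The idea is that a position measurement turns a Slater determinant into another one. By minimality, the force on each measured electron must then be small. This force is a linear statistic of the other electrons, and it determines their positions. The first step is a form of geometric localisation~\cite{Lewin}, and the separation is obtained by averaging, as for classical charges~\cite{PS}.

\begin{proof}
\emph{Step 1. Measurement.} We take $z=0$. Let $\zeta_0^2+\zeta_1^2=1$ be smooth, with $\zeta_1=1$ on $B(0,R)$ and $\zeta_1=0$ outside of $B(0,2R)$. Mark each particle independently with probability $\zeta_1(x)^2$, and call $A$ the set of marked particles, spins included. Given $A$, the other particles have the wave function $\Psi(A,\cdot)\prod\zeta_0(x_i)$. This is a Slater determinant, with a projection $\gamma_A$ whose density $\rho_A$ vanishes on $B(0,R)$. For positions $Z=(z_y)_{y\in A}$, let
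$$\cE_A(Z)=\cE(\gamma_A)+\sum_{y\in A}w*\rho_A(z_y)+\sum_{\{y,y'\}\subset A}w(z_y-z_{y'}).$$
We apply the IMS formula to the partition of unity formed by the products $\prod\zeta_1(x_i)\prod\zeta_0(x_{i'})$, and drop the kinetic energy of the marked particles. This gives $\bE\,\cE_A(A)\leq E+C_Rh^2$. Conversely, adding to $\gamma_A$ bumps at the points $z_y$, with distinct new spins, gives $E\leq\cE_A(Z)+C|A|(a+h^2a^{-2})$. With $a=h^{2/3}$ we obtain
$$\Delta_A:=\cE_A(A)-\inf_Z\cE_A(Z)\geq0,\qquad \bE\,\Delta_A=o(1).$$

\emph{Step 2. Separation and forces.} For $y\in A$ let $\cW_y(z)=\bE[\sum_{x\in X\setminus\{y\}}w(z-x)\,|\,A]$. Then $\cW_y(y)\leq\cW_y(z)+\Delta_A$ for all $z$. Averaging against $P_1(z-y)$ gives
$$\sum_{x\in A\setminus\{y\}}s_1(x-y)\leq2\pi+\Delta_A.$$
Since $s_1\geq|x|^{-1}-1$, the marked particles are $1/9$-separated when $\Delta_A\leq1$. This proves the first claim. On this event, for $|y|\leq R/2$, the Hessian of $\cW_y$ on $B(y,1/20)$ is bounded by $Y=C+C\int|x|^{-3}\rho_A$, and $\bE Y\leq C$. Hence
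$$|\nabla\cW_y(y)|\leq C\big(\sqrt{Y\Delta_A}+\Delta_A\big),$$
which tends to zero in probability.

Define $f_y(x)=\nabla w(y-x)$ for $|x-y|\geq1/10$, and $f_y(x)=(200,0)$ otherwise. Let $Z_y=\sum_{x\in X\setminus\{y\}}f_y(x)$. On the above event, $\bE[Z_y|A]=\nabla\cW_y(y)$. For $R'\leq R/2$, \eqref{eq:det} gives
$$\bE\sum_{y\in X\cap B(0,R')}\Var(Z_y|A)\leq\iint_{|y|\leq R',\ |x|\geq R}\rho(x)\rho(y)|f_y(x)|^2\leq C(R'/R)^2.$$
Now $Z_y$ does not depend on $R$, which is arbitrary, and the number of particles in $B(0,R')$ has a bounded second moment. Writing ${\mathbb P}_\sy$ for the law given a particle at $\sy$, we get $\int_{|y|\leq R'}\rho(\sy)\,{\mathbb P}_\sy(|Z_y|>t)\,\rd\sy=o(1)$ for all $t>0$. By~\eqref{eq:det} applied to $\gamma^\sy$, the centred variable $Z_y$ has a bounded fourth moment under ${\mathbb P}_\sy$. Its variance is thus at most $2t^2+C\,{\mathbb P}_\sy(|Z_y|>t)^{1/2}$, and therefore
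$$\int_{|y|\leq R'}\rho(\sy)\iint|f_y(x)-f_y(x')|^2|\gamma^\sy(x,x')|^2\,\rd x\,\rd x'\,\rd\sy=o(1).$$

\emph{Step 3. Conclusion.} The map $x\mapsto x/|x|^3$ is injective. So $|f_y(x)-f_y(x')|\geq c(\eps,R')$ when $|x|\leq1$, $|x-x'|\geq\eps$ and $2\leq|y|\leq R'$. We write $\gamma=\gamma^\sy+|k_\sy\rangle\langle k_\sy|$ and average over this annulus, whose mass is at least $cR'^2$. The average of $\int_{B(0,1)}|k_\sy|^2$ is at most $C/R'^2$. The left side of~\eqref{eq:offdiag} is thus at most $o(1)+C/R'^2$, and $R'$ is arbitrary.
\end{proof}

\begin{corollary}[Sites]\label{cor:sites}
There are points $x_1,\dots,x_{N'}$ at mutual distances at least $1/11$, unit vectors $\xi_j\in\Ran\gamma$ and $\eps=o(1)$ such that $r(x):=\min_j|x-x_j|\leq C$ and
$$\int_{B(x_j,\eps)}\rho=1+o(1),\qquad \int_{B(x_j,\eps)}|\xi_j|^2=1-o(1),\qquad\int_{B(z,1)\cap\{r\geq\eps\}}\rho=o(1).$$
\end{corollary}

\begin{proof}
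Along any sequence of minimisers and of centres $z$, the measures $\rho(z+\cdot)$ converge vaguely after extraction. By~\eqref{eq:det} and~\eqref{eq:offdiag}, $X-z$ converges in probability to the same limit. This limit is therefore the counting measure of a $1/9$-separated set, which meets every disc of radius $C$. Hence, if $\eps\to0$ slowly enough, a maximal $1/20$-separated family of points $x$ with $\int_{B(x,\eps)}\rho\geq1/2$ has the stated properties, and $\iint_{B\times B^c}|\gamma|^2=o(1)$ for $B=B(x_j,\eps)$. The operator $G=\gamma\1_B\gamma$ then satisfies $\Tr G=1+o(1)$ and $\Tr(G-G^2)=o(1)$. We take for $\xi_j$ its top eigenvector.
\end{proof}

We do not know yet that $N'=N$. Note that a unit vector $u\in\Ran\gamma$ orthogonal to $\xi_j$ has mass $o(1)$ in $B_j$, since $|u|^2\leq\rho-|\xi_j|^2$.

\subsection{Moving an electron costs energy}

The next lemma improves on the minimality of $\gamma$ by letting one neighbour relax.

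\begin{lemma}\label{lem:relax}
Fix $a\leq1/2$. Let $u\in\Ran\gamma$ and $v\in H^1\cap(\Ran\gamma)^\perp$ be unit vectors with $u\perp\xi_k$ and $|\nabla^2w_a*|v|^2|\leq C$ on $B(x_k,1/50)$. Then
$$\langle v,Fv\rangle-\langle u,Fu\rangle-I(u,v)\geq c\min\Big\{1,\big|\nabla w_a*(|v|^2-|u|^2)(x_k)\big|^2\Big\}-C\sqrt a-o(1).$$
\end{lemma}

\begin{proof}
The left side is $\cE(\gamma')-E$, where $\gamma'=\gamma-|u\rangle\langle u|+|v\rangle\langle v|$. Let $U'=w_a*(\rho_{\gamma'}-|\xi_k|^2)$. By~\eqref{eq:Flower} for $\gamma'$ and the concentration of $\xi_k$, removing $\xi_k$ from $\gamma'$ lowers the energy by at least $U'(x_k)-o(1)$. Then~\eqref{eq:add} gives
$$\cE(\gamma')-E\geq U'(x_k)-U'(y)-2\pi a-o(1)\qquad\text{for all }y.$$
The same holds for $\gamma$ itself, with $U=w_a*(\rho-|\xi_k|^2)$. The Hessians of $U$ and $U'$ on $B(x_k,1/50)$ are at most $C+o(1)$, with $C$ independent of $a$. The inequality for $U$ shows that $|\nabla U(x_k)|\leq C\sqrt a+o(1)$. It remains to optimise over $y$ in the inequality for $U'=U+w_a*(|v|^2-|u|^2)$.
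\end{proof}

\begin{proposition}[Potential wells]\label{prop:wells}
We have $M(z)\geq c\,r(z)^2-o(1)$ as matrices.
\end{proposition}

\begin{proof}
Let $M^a(z)\leq M(z)$ be defined as in~\eqref{eq:system} with $w_a$ and $\Phi_a$ in place of $w$ and $\Phi$. Its norm is at most $C_a$. We apply Lemma~\ref{lem:relax} with $v$ a bump at $z$ and with a site such that $1\leq|x_k-z|\leq C$. For unit $u\perp\xi_k$ this gives
$$\langle u,M^a(z)u\rangle\geq c\min\Big\{1,\big|\nabla w(x_k-z)-\nabla w_a*|u|^2(x_k)\big|^2\Big\}-C\sqrt a-o(1).$$
Let $J$ be the set of sites in $B(z,R)$, for a large constant $R$. If $u\perp\xi_j$ for all $j\in J$, then $|\nabla w_a*|u|^2(x_k)|\leq CR^{-2}+o(1)$ and the first term on the right is at least $c$. For $u=\xi_j$ we choose $k\neq j$, so that $u\perp\xi_k$ up to $o(1)$. The first term is then at least $c\min(1,|z-x_j|^2)-Ca-o(1)$, because $x\mapsto x/|x|^3$ is a diffeomorphism of the punctured plane.

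It remains to see that each $\xi_j$ is an eigenvector of $M^a(z)$ up to $o(1)$. This is clear for the terms involving $w_a$. Let $\zeta_j$ be smooth, equal to $1$ on $B(x_j,1/50)$ and supported in $B_j$. The function $w(x-y)(\zeta_j(x)-\zeta_j(y))$ is bounded. Where it is not zero, one of $x,y$ is in $B_j$, and either $|x-y|\geq1/200$ or $r(x),r(y)\geq1/100$. Hence $\|[K,\zeta_j]\|_\HS=o(1)$ and $\|[F,\zeta_j]\gamma\|=o(1)$. So the bounded operator $(F-\mu)\gamma$ commutes up to $o(1)$ with $\gamma\zeta_j\gamma=|\xi_j\rangle\langle\xi_j|+o(1)$, as required. We have proved that $M(z)\geq c\,r(z)^2-C\sqrt a-o(1)$ for every $a$.
\end{proof}

\subsection{Gap and exponential decay}

We set $\Omega_\delta=\{r\geq\delta\}$. We use the following form of the maximum principle: if $f\geq0$ and $h^2\Delta f\geq bf-s$ on $B(x,\ell)$, with constants $b>0$ and $s\geq0$, then
\begin{equation}\label{eq:max}
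f(x)\leq Ce^{-\ell\sqrt b/(2h)}\sup_{B(x,\ell)}f+s/b.
\end{equation}

\begin{lemma}\label{lem:outside}
For fixed $\delta>0$, we have $\sup_{\Omega_\delta}\rho+\|K\1_{\Omega_\delta}\|+\|\gamma\1_{\Omega_\delta}\|\leq e^{-c_\delta/h}$.
\end{lemma}

\begin{proof}
On $\Omega_{\delta/2}$ we have $M\geq c\delta^2$, hence $\Phi-\mu\geq c\delta^2$ and $h^2\Delta|\bu|\geq c\delta^2|\bu|$. The first bound follows from~\eqref{eq:max}. For the second, we use~\eqref{eq:far} and the Schur test with $|\gamma(x,y)|^2\leq\rho(x)\rho(y)$. This gives $\|K\1_{\Omega_\delta}\|\leq C/R+Re^{-c_\delta/h}$, and we optimise over $R$.

For the third bound, let $\theta=e^{\beta\varphi/h}-1$ with $\varphi=\min\{(r-\delta/2)_+,\delta/2\}$. Let $u$ be a normalised top eigenvector of $\gamma\theta^2\gamma$, with eigenvalue $\lambda$. Since $(F-\mu)u\in\Ran\gamma$,
$$0\geq\lambda\langle u,(F-\mu)u\rangle=\Re\langle\theta^2u,(F-\mu)u\rangle\geq c\delta^2\lambda-2\beta^2(\lambda+1)-\|K\theta^2\|.$$
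For $\beta$ small enough $\|K\theta^2\|\leq1$, and $\lambda\leq C_\delta$.
\end{proof}

Let $\theta_0^2+\sum_{j\geq1}\theta_j^2=1$ be a smooth partition of unity, where $\theta_j=1$ on $B(x_j,\delta/2)$ and $\theta_j$ is supported in $B(x_j,3\delta/4)$.

\begin{lemma}[Gap]\label{lem:gap}
We have $N'=N$. On $(\Ran\gamma)^\perp$ we have $F\geq\mu+c$ and, for every small fixed $\delta$, $F-\mu\geq(1-\theta_0^2)/(4\delta)-C$ with $C$ independent of $\delta$.
\end{lemma}

\begin{proof}
By~\eqref{eq:far}, \eqref{eq:offdiag} and Lemma~\ref{lem:outside}, the operator $K$ differs by $o(1)$ in norm from the sum of its restrictions to the discs $B(x_j,\delta/2)$. Hence $F=\sum_{j\geq0}\theta_jF\theta_j+o(1)$, and $\|[F,\theta_j]v\|\leq o(1)(\|v\|+h\|\nabla v\|)$ for each $j\geq0$. For functions supported in $\Omega_{\delta/2}$ we have $F-\mu\geq c\delta^2$. For $v$ supported in $B(x_j,\delta)$, we use~\eqref{eq:Flower} with $u=\xi_j$ and $s_1\geq1/(4\delta)$ to get
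\begin{equation}\label{eq:onsite}
\langle v,(F-\mu)v\rangle\geq\frac1{4\delta}\big(\|v\|^2-|\langle\xi_j,v\rangle|^2\big)-C\|v\|^2.
\end{equation}
Let $\Pi$ be the projection on the span of the $\theta_j\xi_j$, which has rank $N'$. We obtain
\begin{equation}\label{eq:global}
F-\mu\geq c\delta^2\theta_0^2+\Big(\frac1{4\delta}-C\Big)(1-\theta_0^2)-\frac{\Pi}{4\delta}-o(1).
\end{equation}
Fixing a small $\delta$, we see that $F$ has at most $N'$ eigenvalues below $\mu+c$. On the other hand, the $\theta_j\xi_j$ have disjoint supports and energies $\langle\xi_j,F\xi_j\rangle+o(1)$. So $F$ has $N'$ eigenvalues below $\max_j\langle\xi_j,F\xi_j\rangle+o(1)\leq\mu+o(1)$. In particular $N\leq N'$.

Assume that $N<N'$. One of these eigenvalues, $\lambda$, then has a normalised eigenvector $v\perp\Ran\gamma$. We have $\langle\theta_jv,(F-\lambda)\theta_jv\rangle=o(1)$ for $j\geq0$, and $\langle\xi_j,\theta_jv\rangle=o(1)$ for $j\geq1$. The two local inequalities above show that $v$ has mass $o(1)$ in every unit disc. Let $j$ maximise $\langle\xi_j,F\xi_j\rangle$ and let $x_k$ be a site closest to $x_j$. Lemma~\ref{lem:relax} with $u=\xi_j+o(1)$ gives $\lambda-\langle\xi_j,F\xi_j\rangle\geq c-C\sqrt a-o(1)$, a contradiction. Thus $N=N'$ and there is a gap.

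Finally, \eqref{eq:global} on $\Ran\gamma$ and Lemma~\ref{lem:outside} give $\|(1-\Pi)\gamma\|^2\leq C\delta$. As the two ranks are equal, $\|(1-\gamma)\Pi\|^2\leq C\delta$ as well. Inserting this in~\eqref{eq:global} proves the last claim.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:solid}]
Let $\zeta=\zeta_j$ be as in Proposition~\ref{prop:wells} and $Y=(1-\gamma)\zeta\gamma$, so that $\|[\zeta,\gamma]\|_\HS^2=2\|Y\|_\HS^2$. Since $[F,\gamma]=0$,
$$\Tr Y^*FY-\Tr YFY^*=h^2\int\rho|\nabla\zeta|^2+\frac12\iint w(x-y)\big(\zeta(x)-\zeta(y)\big)^2|\gamma(x,y)|^2.$$
By Lemma~\ref{lem:outside}, the right side is at most $e^{-c/h}+C\|Y\|_\HS^2$, and $\|\theta_0Y\|_\HS\leq e^{-c_\delta/h}$. By Lemma~\ref{lem:gap}, the left side is at least $((4\delta)^{-1}-C)\|Y\|^2_\HS-e^{-c_\delta/h}$. Taking $\delta$ small gives $\|Y\|_\HS\leq e^{-c/h}$. Hence $\iint_{B_j\times B_j^c}|\gamma|^2\leq e^{-c/h}$. It follows that $\gamma\1_{B_j}\gamma$ has one eigenvalue $1-O(e^{-c/h})$ and that the others sum to $O(e^{-c/h})$. This is the first claim. Since $\gamma(x,y)$ has a Lipschitz constant $h^{-C}$, we also have $|\gamma(x,y)|\leq e^{-c/h}$ unless $x,y$ are in the same $B_j$.

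For large distances we use a self-consistent version of the Combes-Thomas method~\cite{CT}. Fix $y_0$ and a function $\varphi$ which is constant on each $B_k$ and satisfies $|\nabla\varphi|+|\Delta\varphi|+\big|\varphi-|\cdot-y_0|\big|\leq C$. Write $A_t=e^{t\varphi/h}Ae^{-t\varphi/h}$. Then
$$F_t-F=t\,(2\nabla\varphi\cdot h\nabla+h\Delta\varphi)-t^2|\nabla\varphi|^2-(K_t-K).$$
By the gap, $\gamma_t$ is the integral of the resolvent of $F_t$ on a contour along which $(z-F)^{-1}$ and $h\nabla(z-F)^{-1}$ are uniformly bounded. So there are $\eps_0,C_1>0$ such that $\|\gamma_t\|\leq C_1$ whenever $t\leq\eps_0$ and $\|K_t-K\|\leq\eps_0$. The kernel of $\gamma_t-\gamma$ vanishes on each $B_k\times B_k$. Using~\eqref{eq:far} we find
$$\|K_t-K\|\leq C(1+\|\gamma_t\|)/R+C_R\,e^{(CRt-c)/h}.$$
We choose $R$ large and then $t_1$ small. For $0\leq t\leq t_1$, the bound $\|\gamma_t\|\leq2C_1$ then implies $\|\gamma_t\|\leq C_1$. By continuity, $\|\gamma_{t_1}\|\leq C_1$. Thus $\1_{B(x,1)}\gamma\1_{B(y_0,1)}$ has norm at most $Ce^{-t_1(|x-y_0|-C)/h}$. Its trace norm is bounded and its kernel is Lipschitz, so~\eqref{eq:decay} follows by interpolation.
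\end{proof}

\section{Alignment of the spins: proof of Theorem~\ref{thm:ferro}}

We extract from $\gamma$ one orbital and one spin per site, and compare $\gamma$ with the state in which all these spins are aligned. The couplings of different pairs may have different exponential orders, which we do not know. We therefore measure all errors against a single quantity $\fM$, which vanishes only for polarised states.

\subsection{A localised basis}

Let $\delta>0$ be small. It is fixed after Lemma~\ref{lem:basis}; the constants in~\eqref{eq:udecay}, \eqref{eq:mdecay} and in that lemma do not depend on it.

Let $\chi_j$ be the normalised top eigenvector of $\1_B\gamma\1_B$ for $B=B(x_j,\delta/4)$. By Theorem~\ref{thm:solid} and Lemma~\ref{lem:outside}, the matrix $A_{kl}=\langle\chi_k,\gamma\chi_l\rangle$ has diagonal entries $1-O(e^{-c_\delta/h})$, and the others are at most $e^{-c(1+|x_k-x_l|)/h}$. Let $u_j$ be the normalisation of $\sum_l\gamma\chi_l\,(A^{-1})_{lj}$. The $u_j$ form a basis of $\Ran\gamma$, with $\|u_j-\chi_j\|\leq e^{-c_\delta/h}$ and
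\begin{equation}\label{eq:udecay}
\langle\chi_k,u_j\rangle=0\quad\text{for }k\neq j,\qquad |u_j(x)|\leq e^{-c(1+|x-x_j|)/h}\quad\text{for }x\notin B_j.
\end{equation}
With $\langle x\rangle=1+|x|$, we define $m_{jj}=0$ and, for $j\neq k$,
\begin{equation}\label{eq:mdecay}
m_{jk}:=\sup_x\,\langle x-x_j\rangle^3\langle x-x_k\rangle^3|u_j(x)|\,|u_k(x)|\leq e^{-c_0(1+|x_j-x_k|)/h}.
\end{equation}
Processes involving a third site are bounded by the matrix $\hat m$ below. We set
$$\hat m=\sum_{p\geq2}\big(e^{c_0/(8h)}m\big)^p,\qquad\tilde m=h^{-C}m+C\hat m,$$
where $C$ may increase from line to line. Both matrices satisfy a bound like~\eqref{eq:mdecay}, with a smaller constant in the exponent.

Let $S_{jk}=\langle u_j,u_k\rangle$, $\omega_{jk}=u_j^*u_k$ and $\tau_{kj}=\sum_l(S^{-1})_{kl}\,\omega_{lj}$. Then $Ku_j=\sum_k(w*\tau_{kj})u_k$. We write $Fu_j=\sum_k\lambda_{kj}u_k$ and
$$V_j=w*|u_j|^2,\qquad\eps_j=\langle u_j,Fu_j\rangle,\qquad W_j=\Phi-V_j-\eps_j,\qquad H_j=-h^2\Delta+W_j.$$
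Note that $W_j=M_{u_j}$, so $H_j\geq0$ by~\eqref{eq:Mu}, and that $|\eps_j-\mu|\leq C$. The HF equation becomes
\begin{equation}\label{eq:HFj}
H_ju_j=\sum_k\sigma_{kj}u_k,\qquad\sigma_{kj}=w*\tau_{kj}+\lambda_{kj}-\delta_{kj}(V_j+\eps_j).
\end{equation}
For a weight $\kappa$ we write $\|f\|_\kappa^2=\int\kappa|f|^2$.

\begin{lemma}\label{lem:basis}
\begin{enumerate}[(i)]
\item We have $\|\sigma_{jj}\|_\infty\leq e^{-c/h}$ and, for $k\neq j$,
$$\|\sigma_{kj}\|_\infty\leq\tilde m_{jk},\qquad\big\|w*(\tau_{kj}-\omega_{kj}+S_{kj}|u_j|^2)\big\|_\infty\leq\hat m_{jk}.$$
Moreover, $W_j\geq V_k-C$ on $B_k$.
\item Let $\phi_j^0>0$ be the normalised ground state of $H_j$. Then $H_j\geq ch$ on its orthogonal complement, and $\|u_j-\phi_j^0\nu_j\|_{L^2\cap L^\infty}\leq e^{-c/h}$ for a unit vector $\nu_j\in\cS$. For small $\delta$, both $\phi^0_j$ and $|u_j|$ are at least $e^{-C\delta/h}$ on $B(x_j,2\delta)$.
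\item There is a point $x_j'=x_j+o(1)$ such that, with $\kappa_j=(\sqrt h+|\cdot-x'_j|)^{-1}$,
$$c\kappa_j\leq V_j\leq C\kappa_j,\qquad\|u_j\|_{\kappa_j}\leq h^{-1/4},\qquad\|u_j\|_{1/\kappa_j}\leq Ch^{1/4}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The bounds on $w*\tau_{kj}$ and $w*\tau_{jj}-V_j$ follow from the Neumann series for $S^{-1}$. There is a disc of radius $h^C$ on which $|u_k|\geq1$, hence $|u_l|\leq m_{kl}$ for $l\neq k$. It carries a function $f_k$ with $\langle f_k,u_k\rangle=1$ and $\|f_k\|_{C^2}\leq h^{-C}$. We test the equation
$$(-h^2\Delta+\Phi-\mu)u_j=\sum_l(w*\tau_{lj}+\lambda_{lj}-\mu\delta_{lj})u_l$$
against $f_k$ and invert the matrix $\langle f_k,u_l\rangle=\delta_{kl}+O(h^{-C}m_{kl})$. This gives $|\lambda_{kj}|\leq\tilde m_{jk}$ for $k\neq j$. Then $\eps_j=\sum_kS_{jk}\lambda_{kj}=\lambda_{jj}+O(e^{-c/h})$. The bound on $W_j$ follows from Lemma~\ref{lem:apriori}, since $V_j\leq C$ on $B_k$.

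(ii) We have $\rho-|u_j|^2=O(e^{-c/h})$ on $B_j$. On $B(x_j,1/50)$, therefore, $W_j$ is within $e^{-c/h}$ of a function $\widetilde W$ which is bounded in $C^3$. Proposition~\ref{prop:wells} gives $\widetilde W\geq c|x-x_j|^2-o(1)$. Together with (i), it gives $W_j\geq c$ outside of this disc. Since $\|H_ju_j\|\leq e^{-c/h}$ and $u_j$ concentrates at $x_j$, we have $\widetilde W(x_j)=o(1)$. So $\widetilde W$ has a minimum at a point $x_j'=x_j+o(1)$, with $\widetilde W-\min\widetilde W\geq c|x-x'_j|^2$.

The harmonic approximation~\cite{Simon} is uniform under these bounds. It says that the first eigenvalue of $H_j$ is $\min\widetilde W+O(h)$ and that the next one is larger by at least $ch$. As $H_j\geq0$ and $\|H_ju_j\|\leq e^{-c/h}$, the function $u_j$ is exponentially close to $\phi_j^0\nu_j$ in $L^2$, and also in $L^\infty$ by elliptic estimates. The lower bound on $\phi_j^0$ follows from Harnack's inequality on a chain of discs of radius $h$.

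(iii) The same argument gives $h^2\|\nabla u_j\|^2+\int|x-x_j'|^2|u_j|^2\leq Ch$. This implies the bounds on $u_j$ and the lower bound on $V_j$. For the upper bound at $x$, apply~\eqref{eq:Kato} to $u_j$ if $|x-x_j'|\leq\sqrt h$. Otherwise, apply it to $u_j$ cut off to $B(x,|x-x_j'|/2)$, a function of norm at most $C\sqrt h/|x-x_j'|$.
\end{proof}

We now fix $\delta$ so small that $C\delta\leq c_0/8$ in (ii), and that the two absorptions made in Steps 1 and 2 of Proposition~\ref{prop:pair} below are valid. Constants may depend on $\delta$ from now on.

\subsection{Spins and good pairs}

Let $n_j$ be a normalised top eigenvector of the operator $\int u_j(x)u_j(x)^*\rd x$ on $\cS$. We write
$$u_j=\phi_jn_j+\psi_j,\qquad\phi_j=n_j^*u_j,\qquad d_{jk}=\sqrt{1-|n_j^*n_k|^2}=\|n_jn_j^*-n_kn_k^*\|.$$
Then $\int\overline{\phi_j}\psi_j=0$. By Lemma~\ref{lem:basis}, $\psi_j$ is exponentially small and $\phi_j$ is exponentially close to $\phi_j^0$, up to a phase. Hence $|\int\phi_j^0\psi_j|\leq e^{-c/h}\|\psi_j\|$. The quantity which controls all the errors is
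$$\boxed{\fM^2:=\sum_{j,k}m_{jk}^2d_{jk}^2.}$$
Let $md$ denote the entrywise product. Since $d$ is a distance,
\begin{equation}\label{eq:paths}
(m^p)_{jk}\,d_{jk}\leq\sum_{i=1}^p\big(m^{i-1}(md)\,m^{p-i}\big)_{jk},\qquad\text{hence}\qquad\sum_{j,k}\hat m_{jk}^2d_{jk}^2\leq e^{-c/h}\fM^2.
\end{equation}
Projecting~\eqref{eq:HFj} with $Q_j=1-n_jn_j^*$ gives
\begin{equation}\label{eq:psi}
H_j\psi_j=\sigma_{jj}\psi_j+\sum_{k\neq j}\sigma_{kj}Q_j\psi_k+\sum_{k\neq j}\sigma_{kj}\phi_k\,Q_jn_k,\qquad|Q_jn_k|=d_{jk}.
\end{equation}
We have $\|\sum_ka_k|u_k|\,\|^2\leq2\sum_ka_k^2$. So the gap of $H_j$, an elliptic estimate and the Schur test give
\begin{equation}\label{eq:b}
\sum_jb_j^2\leq h^{-C}\fM^2,\qquad b_j:=\|\psi_j\|_2+\|\psi_j\|_\infty.
\end{equation}

The tails of the orbitals need not be positive, since they contain contributions from the other sites. We control them by analyticity. The following lemma is proved in Appendix~\ref{app:analytic}.

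\begin{lemma}[Tails]\label{lem:tails}
On $\Omega_{\delta/4}$, the derivatives of any order of $u_j$, $V_j$ and $W_j$ are uniformly bounded. If $0<|x_j-x_k|\leq R$, then $m_{jk}\geq e^{-C_R/h}$. For any $C_0>0$, any multi-index $\alpha$ and $j\neq k$,
\begin{equation}\label{eq:product}
|\partial^\alpha u_j|\,|u_k|\leq C_{\alpha,C_0}\,h^{-3|\alpha|/2}\big(m_{jk}+e^{-C_0/h}\big)\qquad\text{on }\Omega_{\delta/2}.
\end{equation}
\end{lemma}

Any two sites are joined by a path of at most $C|x_j-x_k|$ steps of length at most $C$, along which $m\geq e^{-C/h}$. By~\eqref{eq:mdecay} and the triangle inequality for $d$, there is therefore a constant $R_1$ such that the pairs with $|x_j-x_k|>R_1$ contribute at most $e^{-1/h}\fM^2$ to $\fM^2$. For the other pairs we set
$$e_{jk}=\hat m_{jk}+(b_j+b_k)\sup_{\Omega_{\delta/8}}\sqrt\rho.$$
By~\eqref{eq:paths}, \eqref{eq:b} and Lemma~\ref{lem:outside}, $\sum e_{jk}^2d_{jk}^2\leq e^{-4c_1/h}\fM^2$ for some $c_1>0$. We call a pair $j\neq k$ \emph{good} if $|x_j-x_k|\leq R_1$ and $e_{jk}\leq e^{-c_1/h}m_{jk}$. The other pairs are negligible:
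\begin{equation}\label{eq:bad}
\sum_{(j,k)\text{ not good}}\tilde m_{jk}^2d_{jk}^2\leq e^{-c/h}\fM^2.
\end{equation}

\subsection{The overlap charge of a good pair}

\begin{proposition}\label{prop:pair}
Let $(j,k)$ be a good pair, $\omega=\overline{\phi_k}\phi_j$ and $\eta_{jk}=D(\omega)^{1/2}$. Then $m_{jk}\leq h^{-C}\eta_{jk}$ and
\begin{equation}\label{eq:key}
\boxed{\int\omega=o(\eta_{jk}).}
\end{equation}
In addition,
\begin{gather}
\Big|\int V_j\,\omega\Big|+\Big|\int V_k\,\omega\Big|+|\langle\phi_k,H_j\phi_j\rangle|\leq C\eta_{jk},\label{eq:pair1}\\
\int|f|\,|u_k|\,|\sigma_{kj}|\leq Ch^{1/4}\eta_{jk}\|f\|_{\kappa_k}\quad\text{for $f$ supported in }B(x_k,\delta/2).\label{eq:pair2}
\end{gather}
\end{proposition}

\begin{proof}
Within this proof $m=m_{jk}$, and we call \emph{negligible} any quantity which is $O(h^\infty)m$. This includes $e_{jk}$, and also $e^{-C_0/h}$ for a large $C_0$ by Lemma~\ref{lem:tails}.

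\emph{Step 1. Cut-offs.} For a large constant $R_2$, the product $|u_j||u_k|$ is negligible in $L^1\cap L^\infty$ outside of $B(x_j,R_2)$, even with the weights of~\eqref{eq:mdecay}. Near a third site, on $B(x_l,2\delta)$, it is at most $e^{2C\delta/h}m_{jl}m_{lk}\leq\hat m_{jk}$.

On $B(x_k,2\delta)$ we have $|u_l|\leq e^{C\delta/h}m_{lk}$ for all $l\neq k$, and $W_j\geq c/\delta$. By~\eqref{eq:HFj},
$$h^2\Delta|u_j|\geq(c/\delta)|u_j|-h^{-C}m|u_k|-C\hat m_{jk}$$
on this disc. We apply~\eqref{eq:max} with $\ell=\delta/8$. The decay factor $e^{-c\sqrt\delta/h}$ absorbs $e^{C\delta/h}$, since $\delta$ is small. We find that $|u_j|\leq h^{-C}m$ on $B(x_k,\delta)$, and that $u_j$ is negligible on the annulus $\delta/4\leq|x-x_k|\leq\delta$. The same holds with $j$ and $k$ exchanged. We define
$$z=\theta_ku_j,\qquad z'=\theta_ju_k,\qquad\Theta=\vartheta_{2R_2}(\cdot-x_j)\Big(1-\sum_{l\geq1}\theta_l\Big),\qquad\eta=D(\Theta\omega)^{1/2}.$$
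For functions supported in a disc of fixed radius, $D^{1/2}$ is uniformly equivalent to the norm of $H^{-1/2}(\R^2)$. On the support of $\Theta$, both $\omega_{kj}-(n_k^*n_j)\omega$ and $|u_j||u_k|-|\omega|$ are $O(e_{jk})$. Thus, up to terms negligible in $L^1\cap L^\infty$,
\begin{equation}\label{eq:split}
\omega_{kj}=(n_k^*n_j)\,\Theta\omega+u_k^*z+z'^*u_j,\qquad|\omega-\Theta\omega|\leq|u_k||z|+|u_j||z'|,
\end{equation}
and $\Theta\omega$ is negligible on $B(x_j,\delta)\cup B(x_k,\delta)$.

\emph{Step 2. The on-site parts are small.} We write $\kappa=\kappa_k$ and $Z=\|z\|_{\kappa_k}+\|z'\|_{\kappa_j}$. Lemma~\ref{lem:basis} gives $\int|u_k||z|+\int|u_j||z'|\leq Ch^{1/4}Z$. By~\eqref{eq:split} we deduce that $|S_{kj}|\leq C\eta+Ch^{1/4}Z$ and that, on the support of $\theta_k$,
\begin{equation}\label{eq:sigma}
\sigma_{kj}=\lambda_{kj}+w*(u_k^*z)+O(\eta+h^{1/4}Z),
\end{equation}
both up to negligible terms. We test~\eqref{eq:HFj} against $\theta_k^2u_j$. The IMS error is $O(h^\infty)m^2$ by Step 1. So is the contribution of $\lambda_{kj}$, because $\langle\theta_k^2u_j,u_k\rangle=\langle\theta_k^2u_j,u_k-\chi_k\rangle$ by~\eqref{eq:udecay}. Using $W_j\geq V_k-C$, we get
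$$I(u_k,z)-C\|z\|^2\leq Ch^{1/4}\|z\|_\kappa\,(\eta+h^{1/4}Z)+O(h^\infty)m^2.$$
We have $w(x-y)\geq c\sqrt h\,\kappa(x)\kappa(y)$ and $\|u_k\|_\kappa\geq\|u_k\|_{1/\kappa}^{-1}\geq ch^{-1/4}$. Hence
$$I(u_k,z)\geq c\sqrt h\,\big(\|u_k\|_\kappa^2\|z\|_\kappa^2-|\langle u_k,\kappa z\rangle|^2\big)\geq c\min_{t\in\C}\|z-tu_k\|_\kappa^2.$$
For any $t$ we have $|t|\leq|\langle u_k,z\rangle|+\|u_k\|_{1/\kappa}\|z-tu_k\|_\kappa$, and $\langle u_k,z\rangle$ is negligible. Therefore $I(u_k,z)\geq c\|z\|_\kappa^2-O(h^\infty)m^2$, with $c$ independent of $\delta$. This absorbs $C\|z\|^2\leq C\delta\|z\|^2_\kappa$. Adding the same estimate for $z'$, we conclude that
\begin{equation}\label{eq:Z}
Z\leq Ch^{1/4}\eta+O(h^\infty)m.
\end{equation}

\emph{Step 3. Comparison of $m$ and $\eta$.} We have $\|\nabla(\Theta\omega)\|_\infty\leq h^{-C}m$ by~\eqref{eq:product}, and $\|\nabla z\|_\infty+\|\nabla z'\|_\infty\leq h^{-C}m$ by elliptic estimates. The interpolation inequalities
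$$\|f\|_\infty\leq C\|f\|_{H^{-1/2}}^{2/5}\|f\|_{W^{1,\infty}}^{3/5},\qquad\|f\|_\infty\leq C\|f\|_2^{1/2}\|\nabla f\|_\infty^{1/2},$$
together with Step 1 and~\eqref{eq:Z}, give $m\leq h^{-C}(\eta^{2/5}m^{3/5}+\eta^{1/2}m^{1/2})+O(h^\infty)m$. So $m\leq h^{-C}\eta$. Negligible terms are thus $O(h^\infty)\eta$, and $Z\leq Ch^{1/4}\eta$.

For any $f$ we have $D(|u_k||f|)\leq\int V_k|f|^2\leq C\|f\|_\kappa^2$. By~\eqref{eq:split}, this shows that $\eta_{jk}=(1+o(1))\eta$. Since $\int V_k|u_k||z|\leq C\|u_k\|_\kappa\|z\|_\kappa\leq C\eta$, and since $V_j,V_k$ are smooth on the support of $\Theta$, we obtain the first two bounds in~\eqref{eq:pair1}.

Next, we test~\eqref{eq:HFj} against $\theta_ku_k$. We have $H_j=H_k+V_k+O(1)$ on $B_k$, and $H_k(\theta_ku_k)$ is exponentially small. So the left side is $O(\eta)$. By~\eqref{eq:sigma}, the right side is $(1+o(1))\lambda_{kj}+O(\eta)$. Hence $|\lambda_{kj}|\leq C\eta$ and
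$$|\sigma_{kj}|\leq C\eta+w*(|u_k||z|)\qquad\text{on }B(x_k,\delta/2).$$
This implies~\eqref{eq:pair2}, by the Cauchy-Schwarz inequality for $D$. Taking $f=u_k\1_{B(x_k,\delta/2)}$ gives $\int|u_k|^2|\sigma_{kj}|\leq C\eta$. The other terms of $H_j\phi_j=\sum_l\sigma_{lj}\,n_j^*u_l$ have a negligible scalar product with $\phi_k$, which completes the proof of~\eqref{eq:pair1}.

\emph{Step 4. No charge away from the curve $W_j=W_k$.} For $g\in C_c^\infty(\Omega_{\delta/2})$ with bounded support and bounded derivatives, let $J_\alpha(g)=\int g\,\overline{\phi_k}\,\partial^\alpha\phi_j$. By~\eqref{eq:product}, $|J_\alpha(g)|\leq Ch^{-3|\alpha|/2}m$. Consider the difference
$$\langle H_k\phi_k,g\,\partial^\alpha\phi_j\rangle-\langle\phi_k,g\,\partial^\alpha H_j\phi_j\rangle.$$
In the second term we move the derivatives to $\phi_k$, and in both we insert~\eqref{eq:HFj}. Each resulting term contains a third site, or $\sigma_{jj}$ or $\sigma_{kk}$, or is $\tilde m_{jk}$ times an exponentially small function. By~\eqref{eq:product}, the difference is negligible. Computing it directly instead, we find, up to a negligible term,
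$$J_\alpha\big((W_k-W_j)g\big)=h^2J_\alpha(\Delta g)+2h^2\sum_{i=1}^2J_{\alpha+e_i}(\partial_ig)+\sum_{\beta<\alpha}\binom\alpha\beta J_\beta\big(g\,\partial^{\alpha-\beta}W_j\big).$$
Suppose that $|W_k-W_j|\geq c$ on the support of $g$. We can then divide $g$ by $W_k-W_j$, and each use of this identity improves the bound on all the $J_\alpha$ by a factor $h^{1/2}$. After arbitrarily many iterations we see that $\int g\,\omega$ is negligible, hence $o(\eta)$.

\emph{Step 5. No charge on the curve.} Take any sequence of good pairs with $h\to0$ and $L\to\infty$, translated so that $x_j=0$. After extraction, the nearby sites converge, $\eps_j-\eps_k\to b$, and $\Theta\omega/\eta$ converges weakly in $H^{-1/2}(\R^2)$ to a compactly supported distribution $\bar\omega$. On the support of $\Theta$,
$$W_k-W_j=V_j-V_k+\eps_j-\eps_k\longrightarrow\frac1{|x|}-\frac1{|x-\bar x_k|}+b$$
uniformly, where $\bar x_k\neq0$ is the limit of $x_k$. This function has no critical point, because $x\mapsto x/|x|^3$ is injective. Its zero set is thus a smooth curve, which contains the support of $\bar\omega$ by Step 4.

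A distribution in $H^{-1/2}(\R^2)$ supported on a smooth curve vanishes. Indeed, after localising and flattening the curve, its Fourier transform is a polynomial in the normal frequency $p$, and $\int(1+p^2)^{-1/2}\rd p=\infty$. So $\bar\omega=0$, and $\int\Theta\omega=o(\eta)$. The on-site parts contribute at most $Ch^{1/4}Z\leq Ch^{1/2}\eta$, which proves~\eqref{eq:key}.
\end{proof}

\begin{remark}
Step 5 is the place where we really need two dimensions. In $\R^3$ the curve becomes a surface, and a charged surface has a finite Coulomb energy.
\end{remark}

We now define the expected energy gain
$$\fD^2:=\sum_{j<k,\ (j,k)\text{ good}}\eta_{jk}^2d_{jk}^2.$$
By~\eqref{eq:bad} and Proposition~\ref{prop:pair}, we have $\fM\leq h^{-C}\fD$.

\subsection{The transverse components}

The bound~\eqref{eq:b} loses powers of $h$, and we need to improve it. Let
$$\mathcal N_j=h^2\|\nabla\psi_j\|^2+\int(\Phi-\mu+C)|\psi_j|^2,$$
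where $C$ is so large that $\Phi-\mu+C\geq1+V_k$ for all $k$.

\begin{lemma}\label{lem:psi}
We have $\sum_j\mathcal N_j\leq Ch^{1/2}\fD^2$.
\end{lemma}

\begin{proof}
By~\eqref{eq:psi}, \eqref{eq:b} and~\eqref{eq:bad}, we can write $H_j\psi_j=f_j+f_j'$ with
$$|f_j|\leq\sum_{k:\ (j,k)\text{ good}}d_{jk}\1_{B(x_k,\delta/2)}|u_k||\sigma_{kj}|,\qquad\sum_j\|f_j'\|^2=O(h^\infty)\fD^2.$$
The function $f_j$ vanishes on $B_j$, and $|\int\phi_j^0\theta_j\psi_j|\leq e^{-c/h}\|\psi_j\|$. The gap of $H_j$ and the IMS formula thus give
$$\|\theta_j\psi_j\|^2\leq Ch\|\psi_j\|^2+h^{-C}\|f_j'\|^2.$$
Outside of $B(x_j,\delta/2)$ we have $W_j\geq c$ and $V_j\leq C$, hence $\Phi-\mu+C\leq C'W_j$. Inside, $|W_j|+V_j\leq Ch^{-1/2}$. Therefore $\mathcal N_j\leq C\langle\psi_j,H_j\psi_j\rangle+Ch^{-1/2}\|\theta_j\psi_j\|^2$. By~\eqref{eq:pair2} and $V_k\geq c\kappa_k$, we obtain
$$\mathcal N_j\leq Ch^{1/4}\mathcal N_j^{1/2}\Big(\sum_{k:\ (j,k)\text{ good}}\eta_{jk}^2d_{jk}^2\Big)^{1/2}+C\mathcal N_j^{1/2}\|f_j'\|+Ch^{1/2}\mathcal N_j+h^{-C}\|f'_j\|^2,$$
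and the result follows.
\end{proof}

\subsection{Comparison with a polarised state}

Let $\gamma_v$ be the projection on the span of the $v_j=\phi_jn_j$. Let $\gamma_\phi$ be the projection on the span of the $\phi_jn$, for a fixed unit vector $n$, and let $\rho_\phi$ be its density. With $\Phi$ frozen, we define
$$\cF(\gamma')=\Tr(-h^2\Delta+\Phi-\mu)\gamma'-\frac12\iint w(x-y)|\gamma'(x,y)|^2.$$
By minimality,
\begin{equation}\label{eq:three}
0\leq\cE(\gamma_\phi)-\cE(\gamma)=\big[\cF(\gamma_\phi)-\cF(\gamma_v)\big]+\big[\cF(\gamma_v)-\cF(\gamma)\big]+\frac12D(\rho_\phi-\rho).
\end{equation}
We estimate the three terms in turn.

\subsubsection{Aligning the spins}

We normalise the $\phi_j$ here. This multiplies them by $1+O(e^{-c/h})$ and affects none of our estimates. Let $\omega^0_{jk}=\overline{\phi_j}\phi_k$, $S^0=\int\omega^0$ and $T_{jk}=\langle\phi_j,(-h^2\Delta+\Phi-\mu)\phi_k\rangle$. Then
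$$\cF(\gamma_\phi)=\Tr\big(T(S^0)^{-1}\big)-\frac12\iint w(x-y)\Tr\big(\omega^0(x)(S^0)^{-1}\omega^0(y)(S^0)^{-1}\big).$$
The same formula holds for $\gamma_v$, once each entry $(j,k)$ of $T$, $\omega^0$ and $S^0$ is multiplied by $n_j^*n_k$. By~\eqref{eq:HFj}, $|T_{jk}|\leq\tilde m_{jk}$ for $j\neq k$, and $|T_{jj}|\leq h^{-C}$.

We expand $(S^0)^{-1}$ in a Neumann series and split $T$ and $\omega^0$ into diagonal and off-diagonal parts. This writes $\cF$ as a sum over closed paths of sites. For $\gamma_v$, a path with $p$ off-diagonal steps $e$ has the additional factor $G=\prod_e n_{e_-}^*n_{e_+}$, and
\begin{equation}\label{eq:loop}
|1-G|\leq3p^2\sum_ed_e^2.
\end{equation}
To see this, choose the phases so that all the spins of the path have a non-negative scalar product with the first one. Each factor is then within $3(\sum_ed_e)^2$ of $1$.

By~\eqref{eq:loop} and~\eqref{eq:paths} for $\tilde m$, the paths with $p\geq3$ contribute to $\cF(\gamma_\phi)-\cF(\gamma_v)$ at most
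$$h^{-C}\sum_{p\geq3}p^C\sum_{j,k}\tilde m_{jk}\,d_{jk}^2\,(\tilde m^{p-1})_{kj}\leq h^{-C}\sum_{p\geq3}p^{C+1}\|\tilde m\|^{p-2}\|\tilde md\|_\HS^2=O(h^\infty)\fD^2.$$
The paths with $p=2$ have $G=1-d_{jk}^2$ and contribute $\sum_{j<k}d_{jk}^2\cF_{jk}$. With $\omega=\overline{\phi_k}\phi_j$, $\varsigma=\int\omega$ and $\rho_j=|\phi_j|^2$, the expansion gives
\begin{align*}
\cF_{jk}={}&-D(\omega)+2\Re\,\overline\varsigma\,\big(D(\rho_j+\rho_k,\omega)-T_{kj}\big)\\
&+|\varsigma|^2\big(T_{jj}-D(\rho_j)+T_{kk}-D(\rho_k)-D(\rho_j,\rho_k)\big).
\end{align*}
Recall that $-h^2\Delta+\Phi-\mu=H_j+V_j+\eps_j-\mu$. Hence the last parenthesis is $O(1)$. For a good pair, the first parenthesis is $O(\eta_{jk})$ by~\eqref{eq:pair1}, and $\varsigma=o(\eta_{jk})$ by~\eqref{eq:key}. So $\cF_{jk}=-(1+o(1))\eta_{jk}^2$. For the other pairs we use $|\cF_{jk}|\leq h^{-C}\tilde m_{jk}^2$ and~\eqref{eq:bad}. Altogether,
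\begin{equation}\label{eq:first}
\cF(\gamma_\phi)-\cF(\gamma_v)=-(1+o(1))\fD^2.
\end{equation}

\subsubsection{Removing the transverse components}

The exchange term is concave, so the second term of~\eqref{eq:three} is at most $\Tr(F-\mu)(\gamma_v-\gamma)$. We have $-C\leq F-\mu\leq0$ on $\Ran\gamma$ and $\Tr\gamma(1-\gamma_v)=\Tr(1-\gamma)\gamma_v$. Moreover, $\gamma_v\leq2\sum_j|v_j\rangle\langle v_j|$ and $(1-\gamma)v_j=-(1-\gamma)\psi_j$. Using $K\geq0$ and Lemma~\ref{lem:psi}, we get
\begin{equation}\label{eq:second}
\cF(\gamma_v)-\cF(\gamma)\leq\Tr(F-\mu+C)(1-\gamma)\gamma_v\leq C\sum_j\mathcal N_j\leq Ch^{1/2}\fD^2.
\end{equation}

\subsubsection{The change of density}

Suppose that $\int f_k=0$ and $|f_k|\leq a_k\langle x-x_k\rangle^{-3}$. Then
\begin{equation}\label{eq:neutral}
D\Big(\sum_kf_k\Big)\leq C\sum_ka_k^2.
\end{equation}
Indeed, let $g_k$ be the average of a test function $g$ on $B_k$. Then $\int f_kg=\int f_k(g-g_k)$ and
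$$\sum_k\int\frac{|g-g_k|^2}{\langle x-x_k\rangle^{3}}\leq C\iint\frac{|g(x)-g(y)|^2}{|x-y|^3}\leq C\|g\|^2_{\dot H^{1/2}},$$
so~\eqref{eq:neutral} follows by duality.

The density of $\gamma$ is $\sum_k\tau_{kk}$, with $\int\tau_{kk}=1$. We define $\tau_{kk}^v$ and $\tau^\phi_{kk}$ in the same way for the two other families. The difference $\tau^v_{kk}-\tau_{kk}^\phi$ is a sum over closed paths from $k$ with $p\geq2$ steps. By~\eqref{eq:loop} and $d_e^2\leq d_e$, it is bounded by $a_k\langle x-x_k\rangle^{-3}$ with
$$a_k=h^{-C}\sum_{p\geq2}C^p\sum_{i=1}^p\big(m^{i-1}(md)\,m^{p-i}\big)_{kk},\qquad\sum_ka_k^2\leq e^{-c/h}\fM^2.$$
For $\tau_{kk}-\tau_{kk}^v$, we use $u_j^*u_j-v_j^*v_j=|\psi_j|^2$ and $|u_j^*u_l-v_j^*v_l|\leq b_j|u_l|+b_l|u_j|$. We also use the resolvent identity for the two inverse Gram matrices, whose off-diagonal entries are at most $e^{-c(1+|x_j-x_l|)/h}$. Each term contains either a factor $|\psi_j|^2$, or a factor $b_j$ together with at least one other off-diagonal entry. Since $|\psi_j|\leq\min(b_j,|u_j|)$ and $b_j\leq e^{-c/h}$, we can take $a_k=\sum_je^{-c(1+|x_j-x_k|)/h}b_j$. By~\eqref{eq:b}, we again have $\sum a_k^2\leq e^{-c/h}\fM^2$. Thus
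\begin{equation}\label{eq:third}
D(\rho_\phi-\rho)=O(h^\infty)\fD^2.
\end{equation}

\subsubsection{Conclusion}

Inserting~\eqref{eq:first}, \eqref{eq:second} and~\eqref{eq:third} in~\eqref{eq:three} gives $0\leq-(1+o(1))\fD^2$. Hence $\fD=0$ for $h$ small and $L$ large, and so $\fM=0$. By Lemma~\ref{lem:tails} all the $m_{jk}$ with $j\neq k$ are positive, so all the $n_j$ coincide up to phases. By~\eqref{eq:b} all the $\psi_j$ vanish. Therefore $\gamma=\gamma_0\otimes n_1n_1^*$, and $\gamma_0$ minimises the no-spin energy by~\eqref{eq:order}. This proves Theorem~\ref{thm:ferro}.\qed

\appendix

\section{Proof of Lemma~\ref{lem:existence}}\label{app:existence}

To an orthonormal basis $e_1,\dots,e_N$ of $\Ran\gamma$ we associate the operator $\Gamma\geq0$ on $L^2(\T,\C^N)$ with kernel $\Gamma_{il}(x,y)=e_l(y)^*e_i(x)$. It satisfies $\int\Gamma(x,x)\,\rd x=1_{\C^N}$ and ${\rm rank}\,\Gamma\leq\dim\cS$, and every such operator arises in this way. With $\omega_{il}(x)=\Gamma_{il}(x,x)$,
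$$\cE(\gamma)=h^2\Tr(-\Delta\Gamma)+\frac12D\Big(\sum_i\omega_{ii}\Big)-\frac12\sum_{i,l}D(\omega_{il}).$$
The interaction is non-negative, so a minimising sequence has bounded kinetic energy. A subsequence of the operators $\Gamma$ then converges in trace norm, and the constraints pass to the limit. The $\omega_{il}$ converge in $L^1$ and are bounded in $L^2$, because $\sqrt\rho$ is bounded in $H^1$. They thus converge in $L^{4/3}$, where $D$ is continuous. The kinetic energy is lower semi-continuous, so the limit is a minimiser. The relation $[F,\gamma]=0$ is the stationarity of $\cE$ under unitary conjugations.\qed

\section{Proof of Lemma~\ref{lem:tails}}\label{app:analytic}

\subsection{Uniform analyticity}

We claim that, for every fixed $\delta'>0$,
\begin{equation}\label{eq:analytic}
|\partial^\alpha\bu|\leq\alpha!\,C_{\delta'}^{|\alpha|}\qquad\text{on }\Omega_{\delta'}.
\end{equation}
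This gives the bounds on the derivatives of $u_j$, $V_j$ and $W_j$. We use a local distortion~\cite{Hunziker} depending analytically on a parameter, as in~\cite{Angenent}.

Let $B=B(x_0,\delta'/4)$ with $x_0\in\Omega_{\delta'}$. By Lemma~\ref{lem:outside} and~\eqref{eq:system}, $\|\bu\|_{H^1(B)}\leq e^{-c/h}$. We split
$$M=M_0+w*\big(\1_B(|\bu|^2-\bu^*\bu)\big).$$
Then $c\leq M_0\leq C$ on $B$. The matrix $M_0$ is generated by charges outside of $B$, so it is uniformly analytic on compact subsets of $B$. Indeed, its derivatives of order at least two are absolutely convergent integrals, and the first derivative is bounded by interpolation.

Let $\vartheta\in C_c^\infty(B)$ equal $1$ on $B(x_0,\delta'/8)$, and let $\Xi_a(x)=x+a\vartheta(x)$ for small $a\in\R^2$. After this change of variables, \eqref{eq:system} reads
$$\mathcal L_a(\bu\circ\Xi_a)+\mathcal T_a(\bu\circ\Xi_a)=0\qquad\text{in }H^{-1}(B),$$
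where $\mathcal L_a$ is the transform of $-h^2\Delta+M_0$ and $\mathcal T_a$ is cubic. We regard $\bu$ as taking values in a real Hilbert space, which we complexify.

Both maps extend holomorphically to $a$ in a ball of $\C^2$ of fixed radius. There, the form of $\mathcal L_a$ has real part at least $c(h^2\|\nabla\cdot\|^2+\|\cdot\|^2)$. The kernel $w(\Xi_a(x)-\Xi_a(y))$ is bounded by $C/|x-y|$, so $\mathcal T_a$ is a bounded cubic map from $H^1$ to $L^2$. These bounds do not depend on $N$. The equation $\mathcal L_a(\bu+\mathbf v)+\mathcal T_a(\bu+\mathbf v)=0$ is thus solved by contraction in the ball of radius $h^2$ of $H^1_0(B)$, with a solution $\mathbf v_a$ holomorphic in $a$. For real $a$, uniqueness gives $\bu+\mathbf v_a=\bu\circ\Xi_a$. So $a\mapsto\bu(\cdot+a)\in H^1(B(x_0,\delta'/8))$ has a holomorphic extension bounded by $2h^2$. Cauchy's and Sobolev's inequalities give~\eqref{eq:analytic}.

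\subsection{Lower bound on the overlaps}

We use propagation of smallness~\cite{Vessella,AE} in the following form. If $|\partial^\alpha f|\leq\alpha!\,C^{|\alpha|}$ on $B(x,2\ell)$, and if $U\subset B(x,\ell)$ has at least one third of the area of $B(x,\ell)$, then $\sup_{B(x,\ell)}|f|\leq C'(\sup_U|f|)^\beta$. Here $C',\beta>0$ depend only on $C$ and $\ell$.

By Lemma~\ref{lem:basis}, $|\phi_j|\geq e^{-C/h}$ on the annulus $\delta\leq|x-x_j|\leq2\delta$, and similarly for $\phi_k$. We join the two annuli by a chain of at most $C_R$ overlapping discs of a fixed radius in $\Omega_{\delta/4}$. We obtain a disc on two thirds of which $|\phi_j|\geq e^{-C_R/h}$, and on two thirds of which $|\phi_k|\geq e^{-C_R/h}$. Hence $m_{jk}\geq e^{-2C_R/h}$.

\subsection{The product inequality}

The argument follows the potential-theoretic treatment of products of polynomials~\cite{Pritsker}. Fix $x\in\Omega_{\delta/2}$, a real unit vector $e$, and unit vectors $\nu,\nu'\in\cS$. By~\eqref{eq:analytic}, the functions $f(\zeta)=\nu^*u_j(x+\zeta e)$ and $g(\zeta)=\nu'^*u_k(x+\zeta e)$ extend holomorphically to a disc $|\zeta|<2\ell$ of fixed radius, where they are uniformly bounded. Let $p$ and $q$ be their Taylor polynomials of degree $n=\lceil2C_0/h\rceil$. The remainders are $O(2^{-n})$ for $|\zeta|\leq\ell$, so
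$$|pq|\leq\bar m:=m_{jk}+e^{-C_0/h}\qquad\text{on }[-\ell,\ell].$$
Bernstein's inequality for polynomials then gives $|pq(\zeta)|\leq\bar m\,(1+C|\zeta|)^{2n}$ on $\C$.

Let $t=h^{3/2}$. The probability measure $\rd\pi=t\,(2\pi|\zeta|)^{-1}(|\zeta|+t)^{-2}\,\rd^2\zeta$ on $\C$ has the logarithmic potential
$$\int\log|\zeta-\zeta'|\,\rd\pi(\zeta)=\log(|\zeta'|+t).$$
This dominates $\log|\zeta_1-\zeta'|$ whenever $|\zeta_1|\leq t$. Summing over the zeros $\zeta'$ of $p$ and $q$, we find for $|\zeta_1|\leq t$ that
$$\log|p(\zeta_1)q(0)|\leq\int\log|pq|\,\rd\pi\leq\log\bar m+Cnt\log(1/t)\leq\log\bar m+1.$$
Thus $|f(\zeta_1)g(0)|\leq C\bar m$, and Cauchy's inequality gives $|f^{(i)}(0)g(0)|\leq C\,i!\,t^{-i}\bar m$. Every partial derivative is a linear combination of directional derivatives of the same order, which proves~\eqref{eq:product}.\qed

\end{document}
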